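# A doubly logarithmic Alon–Roichman theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(\varepsilon^{-2}\log\log D)$ random elements of a finite or compact group have average of norm at most $\varepsilon$ in any given nontrivial irreducible representation of dimension $D$. The dependence on $D$ is optimal, and this solves a problem of Lovett, Moore and Russell. It follows that, in the Alon–Roichman theorem, the order of the group can be replaced by its number of conjugacy classes. We also prove that $O(\log\log n)$ random elements give an expander Cayley graph of $A_n$ or $S_n$, and that $O(\log n)$ suffice for simple classical groups of dimension $n$, uniformly in the field.

## 1. Introduction

Let $x_1,\dots,x_t$ be independent uniform elements of a finite group $G$. For a unitary representation $\pi$ and $s\le t$, put

$$H_s^\pi=\sum_{i\le s}\frac{\pi(x_i)+\pi(x_i)^{-1}}2,\qquad \lambda_t(G)=\max_{\pi}\frac{\|H_t^\pi\|}{t},$$

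where the maximum is over nontrivial irreducible representations. Thus $\lambda_t(G)$ is the largest absolute value of a nontrivial normalized eigenvalue of the random Cayley graph. Logarithms are natural, and $\tau$ denotes the normalized trace.

### Previous results

Alon and Roichman [AR] proved that $t=O_\varepsilon(\log|G|)$ gives $\mathbb E\lambda_t(G)\le\varepsilon$. For one irreducible representation of dimension $D$, matrix concentration shows that $O(\varepsilon^{-2}\log D)$ elements suffice [AW, LR]. The sharper inequalities of [BvH] also need $t$ to exceed a power of $\log D$.

Wigderson asked whether a bounded number of elements suffices for one irreducible representation. Lovett, Moore and Russell [LMR] showed that $\Omega(\log\log|G|)$ may be needed, and they posed the problem of closing the gap between $\log\log|G|$ and $\log|G|$. They also noted that a positive answer to Wigderson's question would have made $O(\log k(G))$ random elements enough for expansion, where $k(G)$ is the number of conjugacy classes.

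For simple groups of Lie type of bounded rank, two random elements expand [BG, BGGT]; see also [BB]. The corresponding question for unbounded rank is open. For $S_n$, specially chosen bounded generating sets expand [Ka], and random ones expand on $n^c$-tuples for a small $c>0$ [Ca]. For the random Cayley graph itself (see [vH]), I know of no previous bound on the number of generators better than the $O(n\log n)$ of [AR].

### New results

Call a random $D\times D$ unitary $U$ *isotropic* if

$$\mathbb EU=0\quad\text{and}\quad \mathbb E\,UXU^*=\tau(X)I\ \text{ for every matrix }X.$$

By Schur's lemma, $\pi(x)$ is isotropic when $\pi$ is a nontrivial irreducible representation of a compact group and $x$ is Haar distributed.

**Theorem 1.** *Independent isotropic $D\times D$ unitaries $U_1,\dots,U_t$ satisfy*

$$\mathbb E\|U_1+\dots+U_t\|\le 40\sqrt{t\log\log(16D)}.$$

*If $t\ge6400\,\varepsilon^{-2}\log\log(16D)$, then $\mathbb P(\|\sum_i U_i\|>\varepsilon t)\le e^{-\varepsilon^2t/8}$.*

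This matches the lower bound of [LMR], so the answer to their problem is $\Theta(\log\log|G|)$. It also shows that the intended consequence of Wigderson's question holds, although the question itself has a negative answer.

**Theorem 2.** *There is an absolute constant $C$ such that, for every nontrivial finite group $G$, every $\varepsilon>0$ and every $t\ge C\varepsilon^{-2}\log k(G)$,*

$$\mathbb P(\lambda_t(G)>\varepsilon)\le e^{-\varepsilon^2t/16}.$$

For simple groups we can go much further.

**Theorem 3.** *For every $\varepsilon>0$ there is $C$ such that $\mathbb E\lambda_t(G)\le\varepsilon$ and $\mathbb P(\lambda_t(G)>2\varepsilon)\le e^{-\varepsilon^2t/2}$ in each of the following cases.*

*(a) $G$ is $A_n$ or $S_n$, with $n\ge C$ and $t\ge C\log\log n$.*

*(b) $G$ is a simple classical group over any finite field, its natural module has dimension $n\ge C$, and $t\ge C\log n$.*

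Together with [BGGT] for bounded rank, this shows that $O(\log\log|G|)$ random elements give an absolute expected spectral gap in every nonabelian finite simple group. Theorem 3 does not reach a bounded number of generators, and that problem remains open.

### Method

Our argument resembles the strategy of Salehi Golsefidy and Varjú [SV], which goes back to [BG, SX]. There, a ping-pong argument gives an initial *escape* estimate. Repeated *flattening* then raises a small $\ell^2$-norm to a power greater than one, until a trace bound excludes large eigenvalues.

Their flattening uses product theorems, whose constants deteriorate with the rank. We flatten the $\ell^2$-norm of the *tail of the spectrum* instead, and a fresh random generator replaces the product theorem (Lemma 4). For $S_n$, the escape estimate comes from a ping-pong argument at several scales (Lemma 8).

We use three standard facts.

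- By McDiarmid's inequality, each of $\|\sum U_i\|$, $\|H_t^\pi\|$ and $t\lambda_t(G)$ exceeds its mean by $v$ with probability at most $e^{-v^2/2t}$. The same bound holds for the lower tail.
- $\mathbb E\lambda_t(G)$ is nonincreasing in $t$, by averaging over subsets of the generators.
- A random word of length $2m$ in $t$ free generators and their inverses is trivial with probability at most $(2/t)^m$ [Ke].

By the first two facts, Theorem 3 follows if, for each $0<\varepsilon<1$, we prove that $\lambda_t(G)\le2\varepsilon$ with probability $1-o(1)$ as $n\to\infty$, for one value of $t$ of the stated order.

## 2. Flattening the spectrum

Write $x_+=\max(x,0)$ and $\operatorname{Re}U=(U+U^*)/2$. For a parameter $L\ge2$, a Hermitian matrix $H$ and a real number $\theta$, define

$$\Phi(H,\theta)=L^{-2}\,\tau\big((H-\theta)_+^2\big).$$

**Lemma 4.** *If $H$ is fixed, $U$ is isotropic and $Z=\operatorname{Re}U$, then*

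$$\mathbb E\,\Phi(H+Z,\theta+2/L)\le\Phi(H,\theta)+L^{-2}\,\Phi(H,\theta-2L)^2 .$$

*Proof.* Let $Y=(H-\theta)_+$, and let $P$ be the spectral projection of $H$ for $(\theta-L,\infty)$. Then

$$H-Y\le\theta-L(I-P),\qquad \tau(P)\le\Phi(H,\theta-2L).$$

For a unit vector $v$, put $a=\|Pv\|$ and $b=\|(I-P)v\|$. Since $\|Z\|\le1$,

$$\langle(H-Y+Z-PZP)v,v\rangle\le\theta-Lb^2+2ab+b^2\le\theta+\frac{a^2}{L-1}\le\theta+\frac2L .$$

Thus $H+Z-\theta-2/L\le Y+PZP$. Monotonicity of eigenvalues gives

$$\tau\big((H+Z-\theta-2/L)_+^2\big)\le\tau\big((Y+PZP)^2\big).$$

The cross term on the right has mean zero, because $\mathbb EZ=0$. Also $PZP=\operatorname{Re}(PUP)$, so

$$\mathbb E\,\tau\big((PZP)^2\big)\le\mathbb E\,\tau(PUPU^*)=\tau(P)^2 .$$

Dividing by $L^2$ proves the lemma. ∎

**Proposition 5.** *Let $U_1,\dots,U_t$ be independent isotropic $D\times D$ unitaries, and let $H_s=\sum_{i\le s}\operatorname{Re}U_i$. Let $\theta\ge0$ and $0<\alpha<1$, and let $J\ge1$ be an integer with $\alpha^{(3/2)^J}\le1/D$. Let $\mathcal A$ be the event that*

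$$\tau\big((|H_s|-\theta)_+^2\big)\le\alpha t/J\quad\text{for all }s\le t.$$

*Then*

$$\mathbb P\big(\mathcal A\text{ holds and }\|H_t\|>\theta+5\sqrt{tJ}\big)\le2J^2\sqrt\alpha, \tag{1}$$

$$\mathbb P(\mathcal A^c)\le\frac J{\alpha t}\,\mathbb E\,\tau\big((|H_t|-\theta)_+^2\big). \tag{2}$$

*Proof.* For convex $f$, the function $H\mapsto\tau(f(H))$ is convex. Hence $\tau((|H_s|-\theta)_+^2)$ is a submartingale, and (2) is Doob's inequality.

For (1) we may assume $t\ge4J$, since $\|H_t\|\le t$. Put

$$L=\sqrt{t/J},\qquad \alpha_j=\alpha^{(3/2)^j},\qquad \Phi_{j,s}=\Phi(H_s,\ \theta+2jL+2s/L).$$

Then $\Phi_{j,0}=0$, and Lemma 4 gives

$$\mathbb E[\Phi_{j,s+1}\mid U_1,\dots,U_s]\le\Phi_{j,s}+L^{-2}\Phi_{j-1,s}^2 .$$

Let $\mathcal A_j$ be the event that $\Phi_{j,s}\le\alpha_j$ for all $s\le t$. Note that $\mathcal A\subseteq\mathcal A_0$.

Fix $j\ge1$. Let $T$ be the first $s$ at which $\Phi_{j-1,s}>\alpha_{j-1}$ or $\Phi_{j,s}>\alpha_j$, with $T=t$ if there is none. Summing the last inequality up to time $T$ gives

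$$\mathbb E\Phi_{j,T}\le tL^{-2}\alpha_{j-1}^2=J\alpha_{j-1}^2.$$

On $\mathcal A_{j-1}\setminus\mathcal A_j$ we have $\Phi_{j,T}>\alpha_j$. This event therefore has probability at most $J\alpha_{j-1}^2/\alpha_j\le J\sqrt\alpha$. Consequently $\mathbb P(\mathcal A\setminus\mathcal A_J)\le J^2\sqrt\alpha$.

On $\mathcal A_J$ we have $\Phi_{J,t}\le1/D$. Every eigenvalue of $H_t$ is then at most

$$\theta+2JL+2t/L+L\le\theta+5\sqrt{tJ}.$$

The same argument applied to the unitaries $-U_i$ completes the proof. ∎

## 3. Arbitrary groups

*Proof of Theorem 1.* For $\beta>0$ and $|x|\le1$ we have $e^{\beta x}\le\cosh\beta+x\sinh\beta$. Hence $\mathbb Ee^{\pm\beta\operatorname{Re}U_i}\le e^{\beta^2/2}I$. As in [AW], repeated use of the Golden–Thompson inequality gives $\mathbb E\tau(e^{\pm\beta H_t})\le e^{\beta^2t/2}$.

Put $J=\lceil3\log\log(16D)\rceil$, $\theta=4\sqrt{tJ}$ and $\beta=\theta/t$. Then $4\le J\le4\log\log(16D)$. Since $x_+^2\le\beta^{-2}e^{\beta x}$,

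$$\mathbb E\,\tau\big((|H_t|-\theta)_+^2\big)\le2\beta^{-2}e^{-\theta^2/2t}=\frac t{8J}e^{-8J}.$$

Apply Proposition 5 with $\alpha=e^{-7J}$, which is allowed because $(3/2)^J\ge\log D$. We obtain

$$\mathbb P\big(\|H_t\|>9\sqrt{tJ}\big)\le e^{-J}/8+2J^2e^{-7J/2}<1/2 .$$

McDiarmid's lower tail bound now gives

$$\mathbb E\|H_t\|\le9\sqrt{tJ}+\sqrt{2t\log2}\le20\sqrt{t\log\log(16D)}.$$

The unitaries $\sqrt{-1}\,U_i$ are also isotropic, so the same bound holds for the imaginary part of $\sum U_i$. This proves the first claim. The second follows from McDiarmid's inequality with $v=\varepsilon t/2$. ∎

*Proof of Theorem 2.* Pyber [Py] proved that $k(G)\ge c\log|G|/(\log\log|G|)^8$ for large $|G|$, with $c>0$ absolute. Hence $\log\log(16|G|)=O(\log k(G))$ for all nontrivial $G$. For large $C$, Theorem 1 applies to every nontrivial irreducible representation. A union bound gives

$$\mathbb P(\lambda_t(G)>\varepsilon)\le k(G)e^{-\varepsilon^2t/8}\le e^{-\varepsilon^2t/16}.\qquad∎$$

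The double logarithm is necessary even if the elements are chosen optimally. This answers, in the negative, a second question of [LMR]. The proof is a quantitative form of the amenability argument of [Kl, LW].

**Proposition 6.** *Let $\rho$ be the irreducible representation of the affine group of $\mathbb F_p$ on mean-zero functions on $\mathbb F_p$. If $L\ge4$ is an integer and $p\ge L^{1+t+tL^t}$, then all $g_1,\dots,g_t$ satisfy $\|\frac1t\sum\rho(g_i)\|\ge1-3/L$.*

*Proof.* Write $g_i(x)=a_ix+b_i$, and put $[L]=\{1,\dots,L\}$ and $a^u=\prod a_i^{u_i}$. Choose $m\in[L]^t$ and $c_{i,u}\in[L]$, for $i\le t$ and $u\in[L]^t$, independently and uniformly. Let $\nu$ be the law of

$$X=a^m\sum_{i,u}c_{i,u}\,a^{-u}b_i .$$

Applying $g_i$ to $X$ amounts to replacing $m$ by $m+e_i$ and increasing $c_{i,m+e_i}$ by one. This operation is injective, and it stays within the parameter set with probability at least $1-2/L$. Hence $\sum_x\min(\nu(x),g_i\nu(x))\ge1-2/L$.

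The unit vector $f=\sqrt\nu$ therefore satisfies $\langle g_if,f\rangle\ge1-2/L$ for all $i$. Its support has at most $L^{t+tL^t}\le p/L$ points, so its projection on the constants has squared norm at most $1/L$. Subtracting this projection proves the claim. ∎

For Theorem 3 we will verify the event $\mathcal A$ using characters. Let $\mu=\frac1{2t}\sum_i(\delta_{x_i}+\delta_{x_i^{-1}})$, and let $\pi$ have character $\chi$ and dimension $D$. For $|x|\le t$ we have $(|x|-\varepsilon t)_+^2\le t^2(x/\varepsilon t)^{2m}$. Expanding the power of $H_s^\pi$ gives, for all $s\le t$ and $m\ge1$,

$$\tau\big((|H_s^\pi|-\varepsilon t)_+^2\big)\le t^2\varepsilon^{-2m}\sum_g\mu^{*2m}(g)\frac{|\chi(g)|}{D}. \tag{3}$$

## 4. Symmetric and alternating groups

Fix $0<\varepsilon<1$ and put

$$b=\lceil(12e/\varepsilon)^2\rceil,\qquad\gamma=12/\sqrt b\le\varepsilon/e,\qquad t=\lceil b^2\log\log n\rceil .$$

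Throughout this section $n$ is large in terms of $\varepsilon$. The $x_i$ are uniform in $S_n$ until we pass to $A_n$ at the end. Write $\operatorname{fix}g$ for the number of fixed points of $g$, and $\operatorname{supp}g=n-\operatorname{fix}g$. A *letter* is one of the $2t$ formal symbols $x_i^{\pm1}$.

### 4.1. Fixed points of words

Given $0\le s<t$, call $x_i^{\pm1}$ *old* if $i\le s$ and *new* otherwise. Consider a word

$$w=y_kh_{k-1}y_{k-1}\cdots h_1y_1\qquad(k\ge1),$$

where the $y_i$ are new letters and the $h_i$ are possibly empty words in old letters. An index $i$ is *critical* if $y_{i+1}=y_i^{-1}$. The word is *admissible* if it has at most one critical index. Put $F(w)=\operatorname{fix}h_i$ if $i$ is critical, and $F(w)=0$ if no index is critical.

**Lemma 7.** *With probability at least $1-1/n$, the following event $\mathcal E$ holds: for every $s$, every admissible word $w$ of length $\ell$ with $k$ new letters satisfies*

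$$\operatorname{fix}w\le4F(w)+50k^2\ell\log n. \tag{4}$$

Taking $s=0$, we see that on $\mathcal E$ every nonempty reduced word of length $\ell$ satisfies

$$\operatorname{fix}w\le50\ell^3\log n. \tag{5}$$

*Proof.* We expose trajectories, as in [BS]. Fix $s$ and $w$, condition on the old generators, and put $r=2\ell\lceil\log n\rceil$. We claim that

$$\mathbb P\big(\operatorname{fix}w>4F(w)+20k^2r\big)\le2^{-r}.$$

We may assume $20k^2r<n$. Choose $r$ independent uniform starting points, one at a time, and expose the whole trajectory of each. A trajectory consists of points $u_1,v_1,\dots,u_k,v_k$, where $v_i=y_iu_i$ and $u_{i+1}=h_iv_i$. At most $2kr$ points are visited in total. Put $h_k=1$.

Call step $i$ *fresh* if $y_iu_i$ has not yet been exposed. Call it *successful* if it is fresh, neither $v_i$ nor $h_iv_i$ was visited earlier, and, when $i$ is critical, $h_iv_i\ne v_i$.

If $u_1$ was not visited earlier, step 1 is fresh. If step $i$ is successful, then step $i+1$ is fresh. Indeed, if $u_{i+1}\neq v_i$, then $u_{i+1}$ lies on no exposed edge. If $u_{i+1}=v_i$, then the only letter exposed at this point is $y_i^{-1}$, and $i$ is not critical.

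The outcome of a fresh step is uniform on at least $n-kr\ge n/2$ points. So the step fails with probability at most $8kr/n$, plus $2F(w)/n$ at a critical index. If all steps succeed, then $v_k\ne u_1$. Given the earlier trajectories, the probability of returning to the starting point is therefore at most

$$p=(10k^2r+2F(w))/n .$$

Thus $\mathbb E(\operatorname{fix}w/n)^r\le p^r$, and Markov's inequality proves the claim. Finally, $20r\le50\ell\log n$, and the total failure probability is at most $\sum_{\ell\ge1}t(2t)^\ell4^{-\ell\log n}\le1/n$. ∎

### 4.2. Ping-pong

A finite subset $B$ of an $S_n$-set spans a graph, with an edge labelled $x_i$ from $v$ to $x_iv$ whenever both points lie in $B$. Paths may traverse edges in either direction. The *value* of a path is the product of its letters, which carries its initial vertex to its final vertex.

**Lemma 8.** *Assume $\mathcal E$, and let $(\log n)^8\le\Lambda\le n/(\log n)^7$. Suppose that $|B|<\exp(\Lambda/(\log n)^7)$ and that*

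$(*)$ *the value of every closed path in $B$ of length at most $20\Lambda$ has more than $n/2$ fixed points.*

*Then $B$ spans at most $9(t/b)|B|$ edges.*

The proof inserts the generators in batches and gives each vertex a rank. All but a few edges raise the rank of an endpoint, and there are only $O(\log\log n)$ ranks.

*Proof.* **Scales.** Put $R=t^2$, $\ell_1=2R$ and $M_1=2^R$. As long as $\ell_j<\Lambda$, define

$$K_j=\lceil(\Lambda/\ell_j)^{1/3}\rceil\ge2,\qquad\ell_{j+1}=5K_j\ell_j,\qquad M_{j+1}=M_j^{K_j/2}.$$

Let $N$ be the first index with $\ell_N\ge\Lambda$. Since $\log(\Lambda/\ell_{j+1})\le\frac23\log(\Lambda/\ell_j)-\log5$, we have $N\le3\log\log n$. Moreover,

$$K_j^2\ell_{j+1}\le40\Lambda,\qquad\ell_N\le10\Lambda,\qquad\log M_N\ge10^{-N}\ell_N\ge\Lambda/(\log n)^7 .$$

In particular $M_N>|B|$. Put $F_j=5^j\Lambda(\log n)^2$. Since $3\log5<5$, we have $F_N\le n/2$. By (5) and $(*)$, the graph $B$ has girth greater than $2R$.

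**Clusters and ranks.** Divide $x_1,\dots,x_t$ into $T=\lceil t/b\rceil$ consecutive batches of size at most $b$. Let $B_a$ be the graph on $B$ formed by the edges of the first $a$ batches.

A *$j$-cluster at time $a$* is a set $C\subseteq B$, together with a root in $B$ and a path in $B_a$ from the root to each $v\in C$. These paths must have length at most $\ell_j+a$, and their values $g_v$ must satisfy

$$\operatorname{fix}(g_vg_{v'}^{-1})\le F_j\qquad(v\ne v').$$

Note that $\ell_j+a\le2\ell_j$. A subset of a cluster is a cluster, and a cluster remains one at later times.

For $a=0,\dots,T$ we assign each vertex a rank in $\{0,\dots,N-1\}$, nondecreasing in $a$, with two properties.

1. A vertex has rank 0 exactly when its ball of radius $R$ in $B_a$ has fewer than $2^R$ vertices.
2. For $j\ge1$, the vertices of rank $j$ are partitioned into at most $(2b+2)^a|B|/M_j$ $j$-clusters.

At time 0, every vertex has rank 0.

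For $j=1$, property 2 follows from property 1. Indeed, choose a maximal set of rank 1 vertices whose balls of radius $R$ in $B_a$ are disjoint. There are at most $|B|/M_1$ of them, and every rank 1 vertex is within distance $2R$ of one. Use them as roots. For $v\ne v'$ with the same root, $g_vg_{v'}^{-1}$ is nontrivial and has length at most $4R$, so (5) gives the required bound.

**Passing from time $a-1$ to time $a$.** Regard the letters of the first $a-1$ batches as old. In the following three operations, ranks refer to time $a-1$.

*Entry.* A vertex of rank 0 whose ball in $B_a$ has at least $2^R$ vertices is offered rank 1.

*Inheritance.* Let $C$ be a cluster of the partition for rank $j\ge2$, and let $y$ be a letter of batch $a$. Then $yC\cap B$ is a $j$-cluster at time $a$, because conjugation preserves $\operatorname{fix}$. Offer rank $j$ to its vertices with rank in $[1,j)$.

*Extraction.* Fix $j\ge1$, and let $V$ be the set of vertices of rank $j$. Suppose $V$ has a nonempty subset $V'$ with the following property: for each cluster $C$ of the partition that meets $V'$, at least two letters $y$ of batch $a$ are *heavy*, meaning that

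$$|\{v\in C\cap V':yv\in V'\}|\ge\sqrt{M_j}.$$

Start at the root of a cluster meeting $V'$, and repeat the following move $K_j$ times. Select, as a function of the path so far, a heavy letter $y$ for the current cluster that is not the inverse of the previously selected letter. Choose any $v$ in the displayed set. Travel to $v$ through the root of the current cluster, and cross to $yv$. The cluster containing $yv$ becomes the current cluster.

This produces at least $M_j^{K_j/2}=M_{j+1}$ paths, each of length at most $K_j(4\ell_j+1)\le\ell_{j+1}$. Suppose two of them, with values $p$ and $p'$, first differ by choosing $v\ne v'$. After their common initial part is cancelled, $pp'^{-1}$ takes the form

$$\cdots y\,(g_vg_{v'}^{-1})\,y^{-1}\cdots .$$

This word is admissible, since the displayed position is its only critical one. By (4),

$$\operatorname{fix}(pp'^{-1})\le4F_j+50(2K_j)^2(2\ell_{j+1})\log n\le4F_j+16000\Lambda\log n\le F_{j+1}.$$

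By $(*)$, the paths have distinct endpoints. The endpoints therefore form a $(j+1)$-cluster with at least $M_{j+1}$ vertices. In particular $j+1<N$. Offer them rank $j+1$, remove them from $V$, and repeat until no such $V'$ exists. Paths may still pass through removed vertices.

When extraction stops, the remaining set $V$ can be emptied by deleting, one at a time, a cluster with at most one heavy letter relative to what is left. Deleting $C$ removes at most $|C|+2b\sqrt{M_j}$ edges of batch $a$. Summed over $j$, the remaining sets $V$ therefore span at most

$$|B|+2bN(2b+2)^T M_1^{-1/2}|B|\le2|B| \tag{6}$$

edges of batch $a$. Here we used $M_1=2^{t^2}$.

Now promote each vertex that received an offer to the highest rank offered. If this rank is at least 2, assign the vertex to one of the clusters making that offer. For $j\ge2$, each previous $j$-cluster gives rise to at most $2b+1$ clusters, counting itself, and extraction creates at most $|B|/M_j$ more. Properties 1 and 2 are preserved.

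**Counting edges.** An edge of batch $a$ is of one of three kinds.

(i) *An endpoint is promoted at time $a$.* Each vertex is promoted fewer than $N$ times, so there are at most $2bN|B|$ such edges over all batches.

(ii) *An endpoint has rank 0 at time $a$.* There are at most $2|B|$ such edges over all batches. Otherwise they contain a subgraph of minimum degree at least 3. Let $a$ be the last batch occurring in this subgraph. By the girth bound, every vertex of the subgraph has at least $2^R$ vertices in its ball of radius $R$ in $B_a$. But an edge of batch $a$ in the subgraph has an endpoint of rank 0 at time $a$, a contradiction.

(iii) *Neither endpoint is promoted, and both have positive rank.* The ranks are equal, by inheritance, and neither endpoint was extracted. By (6), each batch has at most $2|B|$ such edges.

The total is at most $(2bN+2+2T)|B|\le9(t/b)|B|$. ∎

### 4.3. Escape from elements of small support

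**Lemma 9.** *On $\mathcal E$, we have $\mu^{*2m}\{g:\operatorname{supp}g\le\delta n\}\le\gamma^{2m}$ in both of the following cases:*

*(a) $\delta=1/2$ and $1\le m\le n^{1/4}$;*

*(b) $\delta=(\log n)^{-10}$ and $1\le m\le n/(\log n)^{15}$.*

*Proof.* In case (a), (5) shows that only freely trivial words contribute. Their probability is at most $(2/t)^m\le\gamma^{2m}$.

In case (b), put $\Lambda=m(\log n)^8$ and $r=\lceil\Lambda\log n\rceil$. Let $S_n$ act on $[n]^r$, and let $B_\omega$ be the ball of radius $m$ about a tuple $\omega$. Then

$$|B_\omega|\le(2t+1)^m<\exp(\Lambda/(\log n)^7).$$

A permutation with at most $n/2$ fixed points fixes a uniform tuple with probability at most $2^{-r}$. So the proportion of $\omega$ for which $B_\omega$ violates $(*)$ is at most $(2t+1)^{m+20\Lambda}2^{-r}\le t^{-2m}$.

For every other $\omega$, Lemma 8 applies to all subsets of $B_\omega$. By repeatedly removing a vertex of smallest degree, we can orient the edges of $B_\omega$ so that all out-degrees are at most $18t/b$. All in-degrees are at most $2t$. By the Schur test, the adjacency matrix of $B_\omega$ has norm at most $2\sqrt{(18t/b)(2t)}=\gamma t$. A closed walk of length $2m$ from $\omega$ stays in $B_\omega$, so the return probability is at most $(\gamma/2)^{2m}$.

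Averaging over $\omega$ gives

$$\sum_g\mu^{*2m}(g)\Big(\frac{\operatorname{fix}g}n\Big)^r\le(\gamma/2)^{2m}+t^{-2m}\le2(\gamma/2)^{2m}.$$

Since $(1-\delta)^r\ge2^{-m}$, the claim follows. ∎

### 4.4. Proof of Theorem 3(a)

The *level* of a partition $\xi$ of $n$ is $u=n-\max(\xi_1,\xi_1')$, where $\xi'$ is the conjugate partition. There are at most $2e^{3\sqrt u}$ partitions of level $u$, and their representations have dimension $D\le n^u$.

Roichman [Ro] proved that, for absolute constants $c_0>0$ and $0<\rho_0<1$ and all large $n$,

$$|\chi_\xi(g)|/D\le\max(\xi_1/n,\ \xi_1'/n,\ \rho_0)^{c_0\operatorname{supp}g}.$$

Hence, for an absolute $c>0$,

$$|\chi_\xi(g)|/D\le\exp(-cu\operatorname{supp}(g)/n). \tag{7}$$

**Levels $u\ge(\log\log n)^2$.** Put $c'=\min\{1,\ c/(4\log(1/\gamma))\}$.

- If $u\le n^{1/4}$, take $m=\lfloor c'u\rfloor$ and $\delta=1/2$.
- If $u>n^{1/4}$, take $m=\lfloor u/(\log n)^{15}\rfloor$ and $\delta=(\log n)^{-10}$.

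In both cases $e^{-cu\delta}\le\gamma^{2m}$. On $\mathcal E$, Lemma 9 together with (3) and (7) gives

$$\tau\big((|H_s^\pi|-\varepsilon t)_+^2\big)\le2t^2(\gamma/\varepsilon)^{2m}\le e^{-m}\qquad(s\le t).$$

Apply Proposition 5 with $\theta=\varepsilon t$, $\alpha=e^{-m}$ and $J=\lceil40\log\log n\rceil\le t$. Its hypothesis holds because

$$(3/2)^Jm\ge(\log n)^{16.2}m\ge u\log n\ge\log D.$$

We have $\mathcal E\subseteq\mathcal A$ and $5\sqrt{tJ}\le\varepsilon t$. So the probability that $\mathcal E$ holds and $\|H_t^\pi\|>2\varepsilon t$ is at most $2J^2e^{-m/2}$.

Uniformly over these levels, $m\ge24\sqrt u$ and $m\ge\frac{c'}2(\log\log n)^2$. The probability that $\|H_t^\pi\|>2\varepsilon t$ for some representation of such a level is therefore at most

$$\frac1n+4J^2e^{-c'(\log\log n)^2/8}\sum_{u\ge1}e^{-3\sqrt u}=o(2^{-t}).$$

It remains $o(1)$ after conditioning on all $x_i$ being even. This handles the same levels for $A_n$.

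**Levels $u<(\log\log n)^2$.** Restricted to $G\in\{A_n,S_n\}$, these representations have at most $(\log n)^4$ irreducible constituents in total. Each satisfies $\log\log(16D)\le2\log\log n$. Apply Theorem 1 to each nontrivial constituent, with the $x_i$ uniform in $G$. The total failure probability is at most $(\log n)^4e^{-\varepsilon^2t/8}=o(1)$.

Thus $\lambda_t(G)\le2\varepsilon$ with probability $1-o(1)$. ∎

## 5. Classical groups

Let $G$ be the simple quotient of $\widetilde G=\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$ or $\Omega^{(\pm)}_n(q)$, where $q$ is odd for odd-dimensional orthogonal groups. The natural module is $\mathbb F_Q^n$, with $Q=q^2$ in the unitary case and $Q=q$ otherwise. We assume that $n$ is large. All estimates are uniform in $q$.

In this section, $\operatorname{supp}g$ is the least codimension of an eigenspace of a lift of $g$ over $\overline{\mathbb F}_q$. We use three published results about the nontrivial irreducible characters $\chi$ of $G$, writing $D=\chi(1)$.

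- **Landazuri–Seitz [LaS].** We have $D\ge Q^{c_1n}$ for an absolute $c_1>0$. Trivially, also $D\le Q^{n^2}$.
- **Larsen–Tiep [LT, §5].** We have $|\chi(g)|/D\le D^{-\sigma\operatorname{supp}(g)/n}$ for an absolute $\sigma>0$.
- **Liebeck–Shalev [LiS, Theorem 1.2].** For each fixed $z>0$, we have $\sum_{\chi\ne1}\chi(1)^{-z}\to0$ as $n\to\infty$.

We first prove expansion on a few Grassmannians. This supplies the escape estimate for all other representations.

### 5.1. Actions on subspaces

For $1\le j\le n/10$, let $X_j$ be the set of totally singular $j$-dimensional subspaces. In the linear case, take all $j$-dimensional subspaces.

By Witt's lemma, $G$ is transitive on $X_j$, and the orbit of a pair $(E,E')$ is determined by $\dim(E\cap E')$ and, if there is a form, $\dim(E\cap E'^\perp)$. The isometry supplied by Witt's lemma can be corrected to lie in $\widetilde G$, using a nondegenerate subspace of dimension at least $n-4j$ orthogonal to $E+E'$. Hence $\ell^2(X_j)$ has at most $(j+1)^2$ irreducible constituents.

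Let $f_j(g)$ be the proportion of $X_j$ fixed by $g$.

**Lemma 10.** *We have $|X_j|\ge Q^{jn/2}$. If $\operatorname{supp}g\le n/10$, then $f_j(g)\ge Q^{-jn/5}$.*

*Proof.* Generate a uniform element of $X_j$ by choosing each $v_{i+1}$ uniformly among the singular vectors of $\langle v_1,\dots,v_i\rangle^\perp\setminus\langle v_1,\dots,v_i\rangle$. There are at most $Q^{n-i}$ choices.

Singularity is either automatic or given by one quadratic equation over $\mathbb F_q$. By Warning's second theorem, a subspace of dimension $d$ therefore contains at least $Q^{d-2}$ singular vectors. So if $W$ has codimension $h\le n/10$, at least

$$Q^{n-i-h-2}-Q^i\ge Q^{n-i-h-3}$$

of the choices lie in $W$. Each step stays in $W$ with probability at least $Q^{-h-3}\ge Q^{-n/5}$.

Take $W$ to be the largest eigenspace of a lift of $g$. It is defined over $\mathbb F_Q$, because its dimension exceeds $n/2$. This proves the second claim.

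Taking $h=0$ shows that each step lands in a prescribed $j$-space with probability at most $Q^{2j+3-n}\le Q^{-n/2}$. This proves the first claim. In the linear case, omit the singularity and orthogonality conditions; both probability bounds are then immediate. ∎

### 5.2. Expansion on subspaces

**Lemma 11.** *For each $0<\gamma<1$ there is $C$ such that, for $t=\lceil C\log n\rceil$, the following holds with probability $1-o(1)$: every nontrivial irreducible constituent $\pi$ of every $\ell^2(X_j)$ satisfies $\|H_t^\pi\|\le\gamma t$.*

*Proof.* There are at most $n^3$ constituents. By McDiarmid's inequality, it suffices to show that $\mathbb E\|H_t^\pi\|\le\gamma t/2$ for each of them, when $C$ is large. If $\log q\le n^3$, then $\log\log(16D)\le6\log n$, and this follows from Theorem 1.

Suppose that $\log q>n^3$. We claim that every nonempty reduced word $w$ of length $\ell\le\log q$ satisfies

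$$\mathbb P(w(x_1,\dots,x_t)=1)\le q^{-1/2}. \tag{8}$$

The connected algebraic group $\mathbf G$ underlying $\widetilde G$ is a component of an $\mathbb F_q$-variety defined by equations of degree at most $n$ in at most $2n^2$ variables. (Use restriction of scalars in the unitary case.) So $\deg\mathbf G\le n^{2n^2}$. Inversion on $\mathbf G$ is polynomial of degree at most $n$.

By Borel's theorem [Bo], the word map $w:\mathbf G^t\to\mathbf G$ is dominant. Hence the tuples with scalar value lie in a proper hypersurface section of $\mathbf G^t$, of degree at most $n\ell\cdot n^{2n^2t}$. An affine variety of dimension $d$ and degree $\Delta$ has at most $\Delta q^d$ points over $\mathbb F_q$. Also $|\widetilde G|\ge q^{\dim\mathbf G}/4$. The probability in (8) is therefore at most $4^tn^{2n^2t+1}\ell/q\le q^{-1/2}$, as claimed.

Put $c_2=\min(1/2,c_1\sigma)$, so that $|\chi(g)|/D\le q^{-c_2}$ for $g\ne1$. Let $\kappa=\gamma/4$ and $m=\lfloor c_2\log q/(4\log(1/\kappa))\rfloor$. By (3), (8) and Kesten's bound,

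$$\mathbb E\,\tau\big((|H_t^\pi|-\kappa t)_+^2\big)\le t^2\kappa^{-2m}\big((2/t)^m+2q^{-c_2}\big)\le q^{-2\eta}$$

for some $\eta=\eta(\gamma)>0$.

Apply Proposition 5 with $\theta=\kappa t$, $\alpha=q^{-\eta}$ and $J=\lceil6\log n\rceil$. This is allowed because $(3/2)^J\ge n^{2.4}$ and $D\le q^{2n^2}$. For large $C$, we obtain $\|H_t^\pi\|\le\gamma t/4+5\sqrt{tJ}\le\gamma t/3$ with probability $1-o(1)$. Hence $\mathbb E\|H_t^\pi\|\le\gamma t/2$. ∎

### 5.3. Proof of Theorem 3(b)

Fix $0<\varepsilon<1$ and put

$$a=\min(\sigma/10,\ 3/200),\qquad A=1/20+1/c_1,\qquad\gamma=\varepsilon^{4(A+a)/a}.$$

Take $t$ as in Lemma 11, and let $\mathcal F$ be the event in that lemma.

Let $\pi$ be any nontrivial irreducible representation of $G$, and put $j=\lceil\log D/(20n\log Q)\rceil$. Then $j\le n/10$ and $D^{1/20}\le Q^{jn}\le D^A$. Use the Larsen–Tiep bound when $\operatorname{supp}g>n/10$, and Lemma 10 otherwise. For all $g$, this gives

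$$|\chi(g)|/D\le D^{-\sigma/10}+Q^{jn/5}f_j(g).$$

On $\mathcal F$, taking the normalized trace on $\ell^2(X_j)$ gives

$$\sum_g\mu^{*2m}(g)f_j(g)\le Q^{-jn/2}+\gamma^{2m}.$$

Consequently,

$$\sum_g\mu^{*2m}(g)\frac{|\chi(g)|}D\le2D^{-a}+D^A\gamma^{2m}.$$

Choose $m=\lfloor a\log D/(4\log(1/\varepsilon))\rfloor$. For large $n$, we have $\varepsilon^{-2m}\le D^{a/2}$ and $\gamma^{2m}\le D^{-A-a}$. So, on $\mathcal F$, (3) yields

$$\tau\big((|H_s^\pi|-\varepsilon t)_+^2\big)\le3t^2D^{-a/2}\le D^{-a/4}\qquad(s\le t).$$

Apply Proposition 5 with $\theta=\varepsilon t$, $\alpha=D^{-a/4}$, and an absolute constant $J$ satisfying $(3/2)^J\ge4/a$. For large $n$, we have $\mathcal F\subseteq\mathcal A$ and $5\sqrt{tJ}\le\varepsilon t$. Summing (1) over $\pi$ and using the Liebeck–Shalev theorem, we obtain

$$\mathbb P(\lambda_t(G)>2\varepsilon)\le\mathbb P(\mathcal F^c)+2J^2\sum_{\chi\ne1}\chi(1)^{-a/8}=o(1).\qquad∎$$
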